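\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=black}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}

\DeclareMathOperator{\AKh}{AKh}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\title{Annular Khovanov homology and the volume of closed braids}
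\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the hyperbolic volume of the complement of a closed $n$-braid in the solid torus is at most $C_n$ times the logarithm of the dimension of its annular Khovanov homology. No assumption is made on the braid. The main step is a lower bound for the annular grading $n-2k$ in terms of the dynamics of the $k$-th power of the braid. As applications, using the braid detection theorem of Xie and Zhang \cite{XZ}, we prove that (1) the annular links which share the homology of a given closed braid have bounded volume, and (2) a hyperbolic closed braid is determined up to finite ambiguity by the dimension of its annular Khovanov homology and the genus of its union with the axis.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

Asaeda, Przytycki and Sikora \cite{APS} extended Khovanov homology \cite{Kh} to links in thickened surfaces. For a link $L$ in the thickened annulus $S^1\times D^2$, their invariant is the annular Khovanov homology $\AKh(L)$. We take it with complex coefficients, and write $\AKh(L,i)$ for the summand with annular grading $i$. Xie and Zhang \cite{XZ} constructed an instanton Floer homology for sutured manifolds with tangles, and deduced that $\AKh$ recognizes closed braids among all annular links. This improved a result of Grigsby and Ni \cite{GN}. Together with the work of Baldwin and Grigsby \cite{BG}, it shows that $\AKh$ detects the trivial closed braid. Much less is known about what $\AKh$ remembers of a general closed braid. It detects certain closed $3$-braids \cite{Sau}, and its dimension controls the fractional Dehn twist coefficient \cite{BH}.

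It has long been expected that link homology controls hyperbolic geometry. Following an observation of Dunfield about the determinant, Khovanov \cite{Kh-patterns} found experimentally that the volume of a knot is correlated with the logarithm of the rank of its homology. Champanerkar, Kofman and Purcell \cite{CKP} conjectured that a multiple of this logarithm is an upper bound for the volume. For alternating links, where the rank is governed by the determinant, a bound of this form is due to Stoimenow \cite{Sto}. In this article we prove such a bound for the annular Khovanov homology of every closed braid.

For an annular link $L$, let $\vol(L)$ be the total volume of the hyperbolic pieces in the geometric decomposition of $S^1\times D^2-L$.

\begin{Theorem}\label{thm_main_intro}
For every $n$ there is a constant $C_n$ such that every closed $n$-braid $L$ satisfies
$$
\vol(L)\le C_n\log\dim\AKh(L).
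$$
\end{Theorem}

The logarithm cannot be replaced by a more slowly growing function: for the closures of $(\sigma_1\sigma_2^{-1})^j$ the volume grows linearly in $j$, and the size of the Khovanov complex grows exponentially. By the universal coefficient theorem, the inequality also holds over every other field. Combining it with the braid detection theorem, we obtain a statement whose hypothesis involves only the homology.

\begin{Corollary}\label{cor_volume_intro}
There is a function $V$ such that $\vol(L)\le V(\dim\AKh(L))$ for every annular link $L$ whose homology is one-dimensional in its top annular grading. In particular, the hyperbolic annular links which have the homology of a given closed braid have complements that are Dehn fillings of finitely many hyperbolic manifolds.
\end{Corollary}

\begin{Corollary}\label{cor_finite_intro}
For all $r$ and $g$, there are only finitely many isotopy classes of hyperbolic closed braids $L$ such that $\dim\AKh(L)\le r$ and the union of $L$ with its axis bounds a Seifert surface with $-\chi\le g$.
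\end{Corollary}

The closest earlier result is due to Aougab, Futer and Taylor \cite{AFT}. They estimated the number of fixed points of a \emph{strongly irreducible} pseudo-Anosov map, and used the estimate to bound the volume of its mapping torus by knot Floer homology. Fixed points appear in the next-to-top grading, whose counterpart for a closed $n$-braid is $\AKh(L,n-2)$; see \cite{AGW}. This grading alone cannot prove Theorem \ref{thm_main_intro}. For example, let $\delta$ be a $6$-braid which exchanges two bundles of three strands, and let a $3$-braid $\gamma$ act on one bundle. The closure of $\delta\gamma$ has the same volume as the closure of $\gamma$. However, the skein exact sequence shows that the dimension of its homology in grading $4$ is independent of $\gamma$.

We therefore have to use the lower gradings, where the generators coming from orbits of period $k$ are mixed with those coming from collections of shorter orbits. The following theorem shows that many of them survive, however complicated the rest of the braid is. A \emph{cross} is a pair of arcs between punctures which meet exactly once. The number $N(a,b;\Phi)$, which is defined in Section \ref{sec_cross}, counts the ways in which $\Phi$ stretches the cross $(a,b)$ over itself.

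\begin{Theorem}\label{thm_orbit_intro}
Let $L$ be the closure of an $n$-braid $\beta$. Let $Y$ be a disk in the punctured plane such that $Y,\beta Y,\dots,\beta^{k-1}Y$ are pairwise disjoint up to isotopy. Then for every cross $(a,b)$ in $Y$,
$$
\dim\AKh(L,n-2k)\ge N(a,b;\beta^k).
$$
\end{Theorem}

Our proof does not use gauge theory. By a theorem of Beliakova, Putyra and Wehrli \cite{BPW}, $\AKh(L,i)$ is a Hochschild homology group. A Lefschetz formula of a well-known type (cf.\ \cite{Pol}) bounds its dimension from below by the rank of a matrix of traces. These traces suffer from cancellation. We remove the cancellation by twisting with the grading, as in the quantum annular homology of \cite{BPW} and the $q$-intersection numbers of \cite{SS}, and then keeping only the lowest power of $q$. What remains can be computed in the category of Khovanov and Seidel \cite{KS}. To deduce Theorem \ref{thm_main_intro}, we use the subsurface projections of Masur and Minsky \cite{MM1,MM2} to find a disk and a cross for which $N$ is exponentially large in the volume. The idea of counting orbits by self-overlapping rectangles is also central to \cite{AFT}.

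\begin{remark}
The proof is by contradiction and gives no value for $C_n$. We do not know whether $C_n$ can be chosen independently of $n$, or whether the genus hypothesis can be removed from Corollary \ref{cor_finite_intro}.
\end{remark}

\section{Preliminaries}\label{sec_prelim}

Let $\Sigma_n=\bC-\{1,\dots,n\}$ with $n\ge 3$. The points $1,\dots,n$ are called the \emph{punctures}. A \emph{curve} is an essential simple closed curve. Unless it is said to lie in a subsurface, an \emph{arc} is an embedded arc which joins two distinct punctures. We fix a complete hyperbolic metric of finite area on $\Sigma_n$, represent curves and arcs by geodesics, and identify the universal cover with $\bH^2$. Braids act on $\Sigma_n$ as mapping classes.

\subsection{The Chen--Khovanov categories}\label{subsec_CK}

Fix an integer $\nu\ge1$. For $m\equiv\nu \pmod 2$, let $A_m$ be the Chen--Khovanov algebra \cite{CK} on $m$ points with weight $\nu$. It is a finite-dimensional graded $\bC$-algebra of finite global dimension \cite{BS1}. Let $\cD_m$ be the bounded derived category of finite-dimensional graded $A_m$-modules. The word \emph{degree} refers to the internal grading, normalized so that a dot on a cobordism has degree $2$. We write $\Hom$ for the direct sum of the morphism spaces over all internal and homological shifts, and we ignore overall shifts of objects and functors. We need the following facts.

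\begin{itemize}
\item[(K1)] A tangle from $m$ points to $m'$ points gives a complex of bimodules, and hence a functor $\cD_m\to\cD_{m'}$. The functor is an isotopy invariant up to isomorphism, and is compatible with composition. The complex is the image of Bar-Natan's complex \cite{BN} under a $2$-functor. The functor of a cap is adjoint on both sides to that of the corresponding cup. See \cite{CK,BS2,BPW}.
\item[(K2)] We have $\cD_m=0$ for $m<\nu$, and $A_\nu=\bC$. The algebra $A_{\nu+2}$, with the braid group action on $\cD_{\nu+2}$, is that of Khovanov and Seidel \cite{KS}, graded by path length. See \cite{CK}.
\item[(K3)] If $M$ is the complex of $A_n$-bimodules of a braid with closure $L$, then $\AKh(L,\nu)\cong\HH_*(A_n,M)$ \cite[Theorem C]{BPW}.
\end{itemize}

For an arc $a$ in $\Sigma_m$, a \emph{cup along $a$} is a tangle $U_a$ from $m-2$ points to $m$ points which consists of a pushed-in copy of $a$ and $m-2$ monotone strands. It is unique up to precomposition with a braid. Its reflection $\overline{U}_a$ is the \emph{cap along $a$}. When $m=\nu+2$, we write $P_a=U_a(\bC)$. Since braids act on $\cD_\nu$ by shifts, this object depends only on $a$.

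\subsection{Arcs and turns}\label{subsec_turns}

We need to compute compositions of morphisms between the objects $P_a$. For this purpose we present them as reductions of complexes over a gentle algebra. Orient the circle $\partial\bH^2$.

\begin{Definition}
An ordered pair $t=(\ell,\ell')$ of geodesics in $\bH^2$ is a \emph{turn} if the endpoints can be labelled so that they occur in the cyclic order $\ell_1\le\ell_1'<\ell_2\le\ell_2'<\ell_1$. The closed intervals $[\ell_1,\ell_1']$ and $[\ell_2,\ell_2']$ are the \emph{sweeps} of $t$, and the two components of their complement are the \emph{gaps} of $t$.
\end{Definition}

Two crossing geodesics form a turn in both orders. Two distinct geodesics with a common endpoint form a turn in exactly one order.

Let $m=\nu+2$. The lifts of the arcs $[j,j+1]\subset\Sigma_m$ form a tree whose vertices are the lifts of the punctures. Let $\widetilde G$ be the linear category whose objects are the edges of this tree, with one basis morphism for each turn between edges. The composite of two non-identity basis morphisms is a basis morphism if the three edges have a common vertex, and is zero otherwise. A geodesic $\ell$ between two vertices determines a path in the tree. Let $K(\ell)$ be the complex which has one summand for each edge of this path, with consecutive summands joined by the basis morphism between them.

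\begin{Proposition}\label{prop_gentle}
The space $\Hom(K(\ell),K(\ell'))$ is one-dimensional if $(\ell,\ell')$ is a turn, and is zero otherwise. The composite of the generators for two turns $(\ell,\ell')$ and $(\ell',\ell'')$ is non-zero if and only if $(\ell,\ell'')$ is a turn and $\ell'$ has one endpoint in each of its sweeps.
\end{Proposition}

\begin{proof}
The statement involves only a finite subtree, say with $r$ edges. These edges form a full formal arc system in a disk with $r+1$ marked points. By \cite[Section 3]{HKK} (see also \cite{OPS}), they generate the derived category of the quiver of type $A_r$, and the complexes $K(\ell)$ are its indecomposable objects, indexed by the chords of the disk. If the marked points are numbered from $0$ to $r$, starting anywhere, then the chord $(i,j)$ corresponds to an interval module $M_{ij}$. We have $\mathrm{Ext}^0(M_{ij},M_{kl})\neq0$ exactly when $i\le k<j\le l$, and $\mathrm{Ext}^1(M_{ij},M_{kl})\neq0$ exactly when $k<i\le l<j$. These are the two ways of being a turn. A composite of non-zero maps between interval modules is non-zero whenever there is a non-zero map from the first module to the last. Any turn becomes a map of modules for a suitable starting point, and a factorization of such a map through an indecomposable object can only pass through a module. The second assertion follows.
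\end{proof}

Let $G$ be the algebra obtained from $\widetilde G$ by dividing by the deck group. It is graded so that the full rotation $\omega_j$ about the puncture $j$ has degree $2$. An arc $a$ gives a complex $K_a$ of projective $G$-modules, and $\Hom_G(K_a,K_b)$ has a basis indexed by the turns $(\tilde a,\tilde b)$ between lifts, up to deck transformations. We use the same letter for a turn and its basis element.

The element $\omega=\sum_j(-1)^j\omega_j$ is central in $G$ and is not a zero divisor. The quotient $G/\omega G$ is the zigzag algebra, which is the endomorphism algebra of the sum of the projective modules $P_{[j,j+1]}$. For one of the two orientations of $\partial\bH^2$, which we now fix, the reduction of $K_a$ modulo $\omega$ is the complex that Khovanov and Seidel associate to $a$. By \cite[Section 4]{KS}, this complex is isomorphic to $P_a$. We write $\bar t$ for the reduction of a morphism $t$. There is an exact sequence
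\begin{equation}\label{eqn_reduction}
0\to\operatorname{coker}\omega\to\Hom(P_a,P_b)\to\ker\omega\to0,
\end{equation}
in which $\omega$ acts on $\Hom_G(K_a,K_b)$, and the degrees in $\ker\omega$ are raised by $2$.

\begin{Lemma}\label{lem_independent}
The reductions of the basis elements given by crossing lifts of $a$ and $b$ are linearly independent in $\Hom(P_a,P_b)$.
\end{Lemma}

\begin{proof}
Since $a$ is embedded, $\omega$ acts on $K_a$ by a linear combination of turns $(\tilde a_0,\tilde a_1)$ between distinct lifts with a common endpoint. By \eqref{eqn_reduction}, it suffices to show that such a turn cannot be the first factor of a crossing turn $(\tilde a_0,\tilde b)$. Otherwise, place the common endpoint at infinity in the upper half-plane. By Proposition \ref{prop_gentle}, the interval spanned by $\tilde b$ contains the foot of $\tilde a_1$, and contains the foot of $\tilde a_0$ in its interior. Then $\tilde b$ crosses its image under the deck transformation taking $\tilde a_0$ to $\tilde a_1$. This is impossible because $b$ is embedded.
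\end{proof}

\subsection{Subsurface projections}\label{subsec_proj}

A \emph{domain} is a connected essential subsurface $W\subseteq\Sigma_n$ which is neither an annulus nor a pair of pants. It has one \emph{outer end}, which faces infinity, and at least three \emph{inner ends}. Each inner end is a puncture or a boundary curve enclosing several punctures. Filling in the inner ends gives a punctured disk $\widehat W$.

Let $\cC(W)$ be the curve graph. We write $\pi_W$ and $d_W$ for the subsurface projection and the projection distance of \cite{MM2}, and $d_c$ for the distance in the annulus with core $c$. A curve \emph{cuts} a subsurface if its projection is non-empty. For $Z\subset W$, the maps $\pi_Z$ and $\pi_Z\pi_W$ agree up to bounded error. In the following facts, all constants depend only on $n$ and, in (S4), on $\kappa$.

\begin{itemize}
\item[(S1)] The graph $\cC(W)$ is hyperbolic \cite{MM1}, and its boundary is the space of minimal filling laminations of $W$. If a sequence of curves converges to a boundary point $\cL$, then each of its Hausdorff limits contains $\cL$ \cite{Kla,Ham}.
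\item[(S2)] Let $Z\subsetneq W$ be a domain or an annulus. If all vertices of a geodesic in $\cC(W)$ cut $Z$, then the projection of the geodesic to $Z$ has bounded diameter. Any two curves or boundary points are joined by a \emph{tight} geodesic, and the vertices of a tight geodesic which do not cut $Z$ are consecutive \cite{MM2,Min}.
\item[(S3)] If two domains $W,W'$ are neither disjoint nor nested, and a lamination $\Lambda$ cuts both, then $\min\{d_W(\partial W',\Lambda),d_{W'}(\partial W,\Lambda)\}$ is bounded \cite{Beh}.
\item[(S4)] Put $[x]_\kappa=x$ for $x\ge\kappa$, and $[x]_\kappa=0$ otherwise. For each sufficiently large $\kappa$, and for curves $\gamma,\gamma'$ in $W$, the number $\log(1+i(\gamma,\gamma'))$ is comparable, up to additive and multiplicative constants, to
$$
\sum_{Z}[d_Z(\gamma,\gamma')]_\kappa+\sum_c\log\big(1+[d_c(\gamma,\gamma')]_\kappa\big).
$$
Here $Z$ and $c$ range over the domains and the curves in $W$ \cite{CR,Wat}. For two pants decompositions, the first sum is comparable to their distance in the pants graph \cite{MM2}.
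\end{itemize}

Let $\psi$ be a pseudo-Anosov map of a domain $S$, with invariant laminations $\Lambda^\pm$ and stable translation length $\ell(\psi)$ on $\cC(S)$. For a domain $Z\subsetneq S$, put $\delta_Z=d_Z(\Lambda^-,\Lambda^+)$. We record a well-known consequence of a theorem of Brock.

\begin{Lemma}\label{lem_volume}
For each sufficiently large $\kappa$, there is a constant $C=C(n,\kappa)$ such that the volume of the mapping torus $M_\psi$ is at most
$$
C\Big(\ell(\psi)+\sum_{Z}[\delta_Z]_\kappa\Big),
$$
where the sum is over the $\psi$-orbits of domains $Z\subsetneq S$.
\end{Lemma}

\begin{proof}
Brock \cite{Bro} proved that the volume of a mapping torus is at most a constant times the distance by which the monodromy moves any pants decomposition $x$. Applying this to $\psi^j$ and using (S4), we get
$$
j\vol(M_\psi)\le C'\Big(1+d_S(x,\psi^jx)+\sum_{Z\subsetneq S}[d_Z(x,\psi^jx)]_{2\kappa}\Big).
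$$
By (S2), each $Z$ which contributes has its boundary next to a geodesic from $x$ to $\psi^jx$. The total contribution from near the two ends of the geodesic is bounded independently of $j$. The other terms satisfy $d_Z(x,\psi^jx)\le\delta_Z+\kappa$, and each $\psi$-orbit supplies at most $j+O(1)$ of them. Divide by $j$ and let $j\to\infty$.
\end{proof}

\section{A lower bound for Hochschild homology}\label{sec_trace}

In this section, let $A$ be a finite-dimensional graded $\bC$-algebra of finite global dimension. Let $M$ be a bounded complex of finite-dimensional graded bimodules, and let $F$ be the derived tensor product with $M$.

\begin{Definition}
Let $X,X'$ be objects in the bounded derived category of finite-dimensional graded $A$-modules. A non-zero element $\xi\in\Hom(X,X')$ is a \emph{leading class} if it spans the part of $\Hom(X,X')$ with the smallest degree, all homological degrees being included.
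\end{Definition}

If $\xi$ is a leading class, then the coefficient of $\xi$ in an element of $\Hom(X,X')$ is well-defined.

\begin{Proposition}\label{prop_trace}
Suppose $\xi\in\Hom(X,X')$ is a leading class. For $x\in\Hom(X,FX)$ and $y\in\Hom(FX',X')$, let $\langle x,y\rangle$ be the coefficient of $\xi$ in $y\circ F(\xi)\circ x$. Then the rank of this pairing is at most $\dim\HH_*(A,M)$.
\end{Proposition}

\begin{proof}
Replace $X$ and $X'$ by bounded complexes of projective modules, and $M$ by a bounded complex of projective bimodules. Then $\HH_*(A,M)$ is the homology of $M/[A,M]$. The pairing is a direct sum over the homological degree of $x$. After shifting $M$, it therefore suffices to consider chain maps $x$ and $y$ of homological degree zero, and to bound the rank by $\dim\HH_0(A,M)$.

The Hattori--Stallings supertrace of $x\colon X\to M\otimes_AX$ is a cycle $\tr(x)$ in $M/[A,M]$. The map $y\colon M\otimes_AX'\to X'$ gives a cocycle on the same complex, namely
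$$
\tau_y(m)=\str\big(X'\to X',\ v\mapsto y(m\otimes v)\big).
$$
These satisfy
\begin{equation}\label{eqn_Lefschetz}
\tau_y(\tr x)=\str\big(\Hom(X,X')\to\Hom(X,X'),\ w\mapsto y\circ(1\otimes w)\circ x\big).
\end{equation}
Indeed, the right-hand side can be computed on the complex of $A$-linear maps from $X$ to $X'$. A summand $Ae$ of $X$ contributes the summand $eX'$ to this complex. If $m\in eMe$ is the corresponding diagonal entry of $x$, then the diagonal block of the operator on $eX'$ is $v\mapsto y(m\otimes v)$.

Now extend scalars to $\bC(q)$. Let $M_q$ be obtained from $M$ by twisting the right action with the automorphism $a\mapsto q^{\deg a}a$. The complex $M_q/[A,M_q]$ has a model which is free over $\bC[q^{\pm1}]$ and specializes to $M/[A,M]$ at $q=1$. Hence
$$
\dim_{\bC(q)}\HH_0(A,M_q)\le\dim_\bC\HH_0(A,M).
$$
The map $m\otimes v\mapsto q^{\deg v}m\otimes v$ identifies $M_q\otimes_AX$ with $M\otimes_AX$, and similarly for $X'$. Under these identifications, $1\otimes w$ is multiplied by $q^{\deg w}$. Formula \eqref{eqn_Lefschetz} for $M_q$ then shows that the pairing
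$$
(x,y)\mapsto\str\big(w\mapsto q^{\deg w}\,y\circ F(w)\circ x\big)
$$
has rank at most $\dim\HH_0(A,M)$ over $\bC(q)$. Its values lie in $q^{\deg\xi}\,\bC[q]$, and the coefficient of $q^{\deg\xi}$ is $\langle x,y\rangle$ up to a fixed sign. Dividing by $q^{\deg\xi}$ and setting $q=0$ cannot increase the rank.
\end{proof}

\section{Crosses and periodic orbits}\label{sec_cross}

\subsection{Crosses}\label{subsec_cross}

\begin{Definition}
A \emph{cross} is a pair of arcs $(a,b)$ of one of the following types:
\begin{itemize}
\item[(I)] $a$ and $b$ have four distinct endpoints and meet transversely at one point;
\item[(II)] $a$ and $b$ have exactly one common endpoint and are otherwise disjoint.
\end{itemize}
\end{Definition}

A cross determines two turns $t=(\tilde a,\tilde b)$ and $t'=(\tilde b,\tilde a')$. For type I, we take crossing lifts with $\tilde a'=\tilde a$. For type II, we take three consecutive lifts at a common endpoint. In both cases, each sweep is a point or is cut off by a lift of an embedded arc. For type I, the gaps of each of the two turns are the interiors of the sweeps of the other.

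\begin{Definition}
Two turns are \emph{linked} if the sweeps of one lie in different gaps of the other. For a cross $(a,b)$ and a mapping class $\Phi$, let $N(a,b;\Phi)$ be the number of lifts $\widetilde\Phi$ of $\Phi$ to $\partial\bH^2$ such that $\widetilde\Phi t$ and $t'$ are linked.
\end{Definition}

\begin{Lemma}\label{lem_one_strand}
Let $(a,b)$ and $(\hat a,\hat b)$ be crosses of the same type in $\Sigma_{\nu+2}$. Let $t,t'$ be the turns of the first, and let $s$ be the first turn of the second. Then $\bar t\in\Hom(P_a,P_b)$ and $\bar s\in\Hom(P_{\hat a},P_{\hat b})$ are leading classes. Consider the pairing
$$
\Hom(P_a,P_{\hat a})\times\Hom(P_{\hat b},P_b)\to\bC
$$
which sends $(x,y)$ to the coefficient of $\bar t$ in $y\bar sx$. Its rank is at least the number of deck transformations $g$ such that $gs$ and $t'$ are linked.
\end{Lemma}

\begin{proof}
Write $s=(\ell,\ell')$. If $gs$ and $t'$ are linked, then the endpoints of the four geodesics occur on the circle in the order
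\begin{equation}\label{eqn_order}
\tilde b\le\tilde a'<g\ell\le g\ell'<\tilde b\le\tilde a'<g\ell\le g\ell'.
\end{equation}
Let $x_g$ be the turn $(\tilde a',g\ell)$.

Suppose the crosses have type I. Then $\Hom_G(K_a,K_b)=\bC t$, and $\omega$ acts on it by zero for degree reasons. By \eqref{eqn_reduction}, $\bar t$ is a leading class, and the same holds for $\bar s$. Let $y_g$ be the turn $(g\ell',\tilde b)$. By \eqref{eqn_order} and Proposition \ref{prop_gentle}, $y_gsx_g$ is a non-zero multiple of $t$. For $h\neq g$, the composite $y_hsx_g$ belongs to the pair of lifts $(\tilde a,gh^{-1}\tilde b)$. This pair is not a turn, so the composite is zero. The elements $\bar x_g$ and $\bar y_g$ therefore give an invertible diagonal submatrix of the pairing.

Suppose the crosses have type II. Then $(a,b)$ is the image of $([1,2],[2,3])$ under a braid, so $\Hom(P_a,P_b)$ and $\Hom(P_b,P_a)$ are one-dimensional. They are spanned by $\bar t$ and $\bar t'$, because $t$ and $t'$ have the smallest degrees in their morphism spaces and hence are not divisible by $\omega$. The same holds for $\bar s$. The zigzag algebra is symmetric. Hence on bounded complexes of projective modules over it there is a trace $\tau$, cyclic up to sign, which pairs $\Hom(P,P')$ perfectly with $\Hom(P',P)$. The coefficient in question equals
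$$
\pm\,\tau(y\bar sx\bar t')/\tau(\bar t\,\bar t'),
$$
so the rank of our pairing is the rank of the map $x\mapsto\bar sx\bar t'$. By \eqref{eqn_order} and Proposition \ref{prop_gentle}, $sx_gt'$ is a non-zero multiple of the crossing turn $(\tilde b,g\ell')$. Different elements $g$ give different basis elements, and Lemma \ref{lem_independent} finishes the proof.
\end{proof}

\subsection{Adding cups}\label{subsec_cups}

The next lemma lets us pass from $\cD_{\nu+2}$ to the categories $\cD_{\nu+2k}$.

\begin{Lemma}\label{lem_cup}
Let $(a,b)$ be a cross in a disk $Y\subset\Sigma_m$. One can choose cups $U_a$ and $U_b$ which are vertical outside $Y$, and a natural transformation $\zeta\colon U_a\to U_b$, with the following property. Suppose $V,V'\in\cD_{m-2}$, and $V'$ is annihilated by the cap along every arc in $Y$. If $w\in\Hom(V,V')$ is a leading class, then so is
$$
\zeta\circ U_a(w)\in\Hom(U_aV,U_bV').
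$$
\end{Lemma}

\begin{proof}
Let $T=\overline U_aU_b$. By adjunction, we need a natural transformation $\eta$ from the identity to $T$ such that $\eta\circ w$ is a leading class of $\Hom(V,TV')$. For type II, the tangle $T$ is a braid. We choose $U_b$ so that this braid is trivial, and let $\eta$ be an isomorphism.

For type I, we can choose the cups so that $T$ is a clasp between two strands which are joined by an arc $e\subset Y$, and is vertical elsewhere. Changing $U_b$ by a half twist along $e$, in the appropriate direction, replaces the clasp by its mirror image. For one of the two clasps, the Bar-Natan complex is homotopy equivalent to a complex
$$
U_e\overline U_e\longrightarrow\mathrm{id}\longrightarrow\mathrm{id},
$$
whose second map is a linear combination of dots. This is the usual complex of a full twist on two strands, turned on its side. Let $\eta$ be the inclusion of the last term. Since $\overline U_eV'=0$, the object $TV'$ is the cone of an endomorphism of $V'$ with degree $2$. The long exact sequence of this cone shows that $\eta$ induces an isomorphism $\Hom(V,V')\to\Hom(V,TV')$ in all degrees less than $\deg w+2$.
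\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_orbit_intro}]
Put $\nu=n-2k$. Since $Y$ contains at least three punctures, $\nu\ge1$. Let $Y_j$, $a_j$, $b_j$ be the images of $Y$, $a$, $b$ under $\beta^j$. The disks $Y_1,\dots,Y_{k-1}$ are disjoint from each other, from $Y_0$, and from $Y_k$. Apply Lemma \ref{lem_cup} to $(a_j,b_j)$ for $1\le j\le k-1$ and compose the results. This gives two functors and a natural transformation
$$
U,U'\colon\cD_{\nu+2}\to\cD_n,\qquad\zeta\colon U\to U'.
$$
The source corresponds to the plane in which two punctures have been removed from each of $Y_1,\dots,Y_{k-1}$. We identify this plane with $\Sigma_{\nu+2}$.

The crosses $(a_0,b_0)$ and $(a_k,b_k)$ lie in the complement of $Y_1\cup\dots\cup Y_{k-1}$, which is $\pi_1$-injective in both $\Sigma_n$ and $\Sigma_{\nu+2}$. Linking of their turns can be read off in the universal cover of this complement. Lemma \ref{lem_one_strand} therefore gives leading classes $\bar t$ and $\bar s$, and a pairing
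\begin{equation}\label{eqn_small_pairing}
\Hom(P_{a_0},P_{a_k})\times\Hom(P_{b_k},P_{b_0})\to\bC
\end{equation}
with rank at least $N(a,b;\beta^k)$.

Let $F$ be the functor of $\beta$, and put $X=U(P_{a_0})$ and $X'=U'(P_{b_0})$. The object $X$ is obtained from $\bC\in\cD_\nu$ by cups along $a_0,\dots,a_{k-1}$, so $FX$ is obtained by cups along $a_1,\dots,a_k$. The same applies to $X'$. Hence we can fix isomorphisms
$$
FX\cong U(P_{a_k}),\qquad FX'\cong U'(P_{b_k}).
$$
We claim that $\xi=\zeta\circ U(\bar t)$ and $\zeta\circ U(\bar s)$ are leading classes of $\Hom(X,X')$ and $\Hom(FX,FX')$. To see this, add the cups one at a time and use Lemma \ref{lem_cup}. The hypothesis of that lemma holds because a cap in $Y_j$ is disjoint from all the earlier cups. It can be isotoped below them, and the resulting functor factors through $\cD_{\nu-2}=0$.

Since $F$ is an equivalence, $F(\xi)$ is also a leading class. Thus $F(\xi)=\lambda\,\zeta\circ U(\bar s)$ for some $\lambda\neq0$. For $x$ and $y$ as in \eqref{eqn_small_pairing}, the naturality of $\zeta$ gives
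$$
U'(y)\circ F(\xi)\circ U(x)=\lambda\,\zeta\circ U(y\bar sx).
$$
Consequently $\langle U(x),U'(y)\rangle$ is $\lambda$ times the pairing \eqref{eqn_small_pairing}. The theorem now follows from Proposition \ref{prop_trace} and (K3).
\end{proof}

\section{Existence of crosses with many returns}\label{sec_geometry}

We say that a geodesic in $\bH^2$ \emph{passes through} a turn if it has one endpoint in each gap. A curve or lamination passes through a turn $h$ \emph{times} if $h$ of the geodesics in its preimage do.

\subsection{Construction of crosses}\label{subsec_construction}

\begin{Lemma}\label{lem_existence}
There is a constant $D=D(n)$ such that the following hold for every domain $W$.
\begin{itemize}
\item[(a)] Let $\cL^-$ and $\cL^+$ be distinct minimal filling laminations of $W$. Then there is a cross in $\widehat W$ such that $\cL^-$ passes through $t$ and $\cL^+$ passes through $t'$.
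\item[(b)] Let $c$ be a curve in $W$, let $c'$ be a curve in $\Sigma_n$ which cuts $W$, and let $\gamma$ be a component of $c'\cap W$. Suppose $d_W(c,\gamma)$ is sufficiently large. Then there are a cross $(a,b)$ in $\widehat W$ and a curve $s$ in $W$ such that
$$
d_W(s,c)\le D,\qquad d_c(a,c')\le D,\qquad d_{c'}(a,c)\le D,
$$
the curve $c$ passes through $t$, and $c'$ passes through $t'$ at least $i(s,\gamma)/D-D$ times.
\end{itemize}
\end{Lemma}

\begin{proof}
Regard all the ends of $W$ as punctures. Consider an ideal quadrilateral $Q$ in $W$ with embedded interior. Suppose its corners are at inner ends, and no end has more corners than the number of punctures it encloses. Prolonging the corners along disjoint paths to distinct punctures turns the diagonals of $Q$ into a cross of type I in $\widehat W$. A geodesic which crosses two opposite sides of a lift of $Q$ passes through $t$ or $t'$, depending on the pair of sides. Exchanging $a$ and $b$ exchanges $t$ and $t'$.

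{\bf Case 1. $W$ has at least four inner ends.} Choose four of them, and consider pairs $E=\{e,e'\}$ of disjoint arcs in $W$ which join them in pairs. Suppose a leaf segment of $\cL^+$, or a segment of $\gamma$, runs from $e$ to $e'$ with interior disjoint from $E$. A neighborhood of the union of $E$ and this segment determines a quadrilateral $Q$ as above. One pair of opposite sides of $Q$ is $E$. Call the other pair $E^*$, and call the replacement of $E$ by $E^*$ a \emph{move}. For a compactly supported measured lamination $\mu$ we have
\begin{equation}\label{eqn_move}
i(E^*,\mu)-i(E,\mu)=2(h^*-h),
\end{equation}
where $h$ and $h^*$ are the measures of the leaves crossing both sides in $E$, and both sides in $E^*$, of a lift of $Q$. At most one of $h$ and $h^*$ is non-zero.

For (a), choose transverse measures on $\cL^\pm$. A move along $\cL^+$ is always possible, and it strictly decreases $i(E,\cL^+)$. The two laminations jointly fill $W$, so only finitely many pairs $E$ have intersection numbers with both below a given bound. Hence some move increases $i(E,\cL^-)$. By \eqref{eqn_move}, its quadrilateral gives the desired cross.

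For (b), start with a pair such that $i(E,c)\le2$. For any such pair, let $p$ be the number of segments of $\gamma-E$ which join $e$ to $e'$. Take a regular neighborhood of the union of $e$ and the segments which join $e$ to itself. One of its boundary curves $s$ separates $e$ from $e'$. This curve is essential and disjoint from $E$, so $d_W(s,c)$ is bounded. Moreover $i(s,\gamma)\le p+2$. In particular, $p>0$ when $d_W(c,\gamma)$ is large. The $p$ segments fall into a bounded number of parallel classes, and we perform the move along the most numerous class. It strictly decreases $i(E,\gamma)$, since $E^*$ can be drawn along $E$ and the segment. If $c$ does not cross both sides in $E^*$ of $Q$, then $i(E^*,c)\le2$ by \eqref{eqn_move}, and we repeat. The process must stop. It gives a cross such that $c$ passes through $t$, and $c'$ passes through $t'$ the required number of times.

To estimate the twisting, we use the following coordinates. Let $\tilde c'$ be a lift of $c'$. Identify both components of $\partial\bH^2-\partial\tilde c'$ with $\bR$, so that a generator of the stabilizer of $\tilde c'$ acts on each by adding $1$. A geodesic which crosses $\tilde c'$ has endpoints $(x,y)\in\bR^2$, and we put $\tw=x-y$. For two simple geodesics, $d_{c'}$ equals the absolute difference of these numbers up to a universal error. Note also:
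\begin{equation}\label{eqn_short}
\text{a sweep of a cross which misses $\partial\tilde c'$ has length at most $1$.}
\end{equation}
Indeed, the geodesic which cuts it off does not cross its own translates.

Choose $\tilde c'$ to pass through $t'$. Then $\tilde a$ has one endpoint in each sweep of $t'$, and so does a lift of $c$ which passes through $t$. By \eqref{eqn_short}, $d_{c'}(a,c)$ is bounded. The same argument bounds $d_c(a,c')$.

{\bf Case 2. $W$ has three inner ends.} Write $W$ as the quotient of $\bR^2-\bZ^2$ by the group generated by $2\bZ^2$ and $-1$. Then $\cC(W)$ is the Farey graph. Each rational slope determines one arc between two inner ends, and the two arcs of a Farey edge have exactly one end in common. The three edges of a Farey triangle give three different common ends.

Call an inner end \emph{thick} if it encloses more than one puncture. Choose a Farey edge which separates the slopes of $\cL^-$ and $\cL^+$, or those of $c$ and $\gamma$. If there is a thick end, fix one, and arrange that it is not the common end of the chosen edge. One of any two consecutive separating edges will do. In (b) we take one of the first two, counted from $c$. Choose coordinates in which the two arcs run from $(0,0)$ to $(1,0)$ and $(0,1)$, with the fixed thick end, if any, at $(1,0)$. The two given slopes then have opposite signs.

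If there is no thick end, these two arcs form a cross of type II. Otherwise, the quadrilateral with corners $(0,0)$, $(1,0)$, $(0,1)$, $(-1,0)$ gives a cross of type I. In either case, a straight line which crosses the segments from $(0,0)$ to $(1,0)$ and to $(0,1)$ passes through one turn. A line which crosses the segments from $(0,0)$ to $(0,1)$ and to $(-1,0)$ passes through the other. A curve or lamination whose slope has the appropriate sign has such a lift, and this proves (a).

In (b), write the slope of $\gamma$ as $\mp p/p'$ in lowest terms. The lifts of $\gamma$ run along lines $px\pm p'y=j$, where $j$ ranges over a coset of $2\bZ$. Every line with $0<\pm j<\min(p,p')$ gives a passage. The required count follows by taking $s$ to be whichever endpoint of the Farey edge meets $\gamma$ less. Finally, the slope of $a$ is joined to $c$ by a path of bounded length whose vertices all cross $c'$, and it is joined to $\gamma$ by a geodesic which avoids $c$. For type II this bounds $d_{c'}(a,c)$ and, by (S2), $d_c(a,c')$. For type I the argument of Case 1 applies.
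\end{proof}

\subsection{Counting returns}\label{subsec_counting}

We give two lower bounds for $N(a,b;\Phi)$. The first applies in the presence of large twisting.

\begin{Proposition}\label{prop_twist}
Let $c$ be a curve in a domain $W$, suppose $\Phi c$ cuts $W$, and let $\gamma$ be a component of $\Phi c\cap W$. Suppose $d_W(c,\gamma)$ and $d_c(\Phi^{-1}c,\Phi c)$ are sufficiently large in terms of $n$. Then there are a cross $(a,b)$ in $\widehat W$ and a curve $s$ in $W$ such that $d_W(s,c)\le D$ and
$$
N(a,b;\Phi)\ge i(s,\gamma)/D-D.
$$
\end{Proposition}

\begin{proof}
Apply Lemma \ref{lem_existence}(b) with $c'=\Phi c$. By equivariance and the triangle inequality,
\begin{align*}
d_{c'}(a,\Phi a)&\ge d_{c'}(c,\Phi c')-d_{c'}(a,c)-d_{c'}(\Phi a,\Phi c')\\
&\ge d_c(\Phi^{-1}c,\Phi c)-2D.
\end{align*}
Fix a lift $\tilde c$ which passes through $t$. For each lift $\tilde c'$ which passes through $t'$, choose a lift $\widetilde\Phi$ taking $\tilde c$ to $\tilde c'$. Each of the turns $t'$ and $\widetilde\Phi t$ then has one sweep on each side of $\tilde c'$. By \eqref{eqn_short} these four sweeps have length at most $1$, whereas the values of $\tw$ on $\tilde a'$ and $\widetilde\Phi\tilde a$ are far apart. We can therefore change $\widetilde\Phi$ by a translation along $\tilde c'$ so that the sweep of $\widetilde\Phi t$ is strictly ahead of that of $t'$ on one side, and strictly behind it on the other. Then $\widetilde\Phi t$ and $t'$ are linked. Different lifts $\tilde c'$ give different lifts $\widetilde\Phi$.
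\end{proof}

\begin{Proposition}\label{prop_limit}
Let $m$ be a curve in a domain $Z$. Let $\Phi_i$ be a sequence of braids such that $\pi_Z(\Phi_i^{\pm1}m)$ converge to distinct boundary points $\cL^\pm$ of $\cC(Z)$. Then there are a cross $(a,b)$ in $\widehat Z$ and an integer $R$ such that, for all large $i$,
$$
N(a,b;\Phi_i)\ge\big\lfloor i(m,\Phi_im)/R^2\big\rfloor.
$$
\end{Proposition}

\begin{proof}
Take the cross of Lemma \ref{lem_existence}(a). A leaf of $\cL^-$ which passes through $t$ crosses infinitely many lifts of $m$ in each direction. Choose two of these lifts so far out that the half-planes beyond them have their ideal boundaries in the two gaps of $t$. Call this pair of lifts $\Pi^-$. Define $\Pi^+$ in the same way from $\cL^+$ and $t'$.

We claim that there is an integer $R$ such that, for large $i$, any $R$ consecutive lifts of $m$ crossed by a lift of $\Phi_i^{\pm1}m$ include a translate of $\Pi^\pm$. Suppose not, and take longer and longer runs which include no such translate. Move their middle crossings into a compact set by deck transformations, and pass to a limiting geodesic $\ell$. It passes through a point on a lift of $m$. Each component of $\Phi_i^{\pm1}m\cap Z$ is disjoint from a curve in $\pi_Z(\Phi_i^{\pm1}m)$. By (S1), the part of $\ell$ in the corresponding lift of $Z$ does not cross $\cL^\pm$. The complementary regions of $\cL^\pm$ in $Z$ are ideal polygons and crowns around single ends, so at least one end of $\ell$ is asymptotic to a leaf. Every half-leaf is dense, hence $\ell$ crosses both lines of a translate of $\Pi^\pm$. The approximating geodesics then do the same within a bounded number of crossings. This contradiction proves the claim.

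Fix a large $i$, write $\Phi=\Phi_i$, and put $h=\lfloor i(m,\Phi m)/R\rfloor$. One period of a lift of $\Phi^{-1}m$ contains $h$ disjoint runs of $R$ crossings. By the claim, there are $h$ distinct lifts $\ell_1,\dots,\ell_h$ of $\Phi^{-1}m$ which cross both lines of $\Pi^-$. They are disjoint, and they all pass through $t$. Let $\tilde m$ be one line of $\Pi^-$, and number the $\ell_j$ in their order along $\tilde m$.

Choose a lift $\widetilde\Phi$. The geodesics $\widetilde\Phi\ell_j$ are lifts of $m$, and they are crossed by the lift $\widetilde\Phi\tilde m$ of $\Phi m$. By the claim, there are at least $\lfloor h/R\rfloor$ translates $g\Pi^+$ among the lifts of $m$ which $\widetilde\Phi\tilde m$ crosses from $\widetilde\Phi\ell_1$ to $\widetilde\Phi\ell_h$. One sweep of $\widetilde\Phi t$ lies beyond $\widetilde\Phi\ell_1$, and the other lies beyond $\widetilde\Phi\ell_h$. Hence for each such $g$ these sweeps lie in different gaps of $gt'$, which says that $g^{-1}\widetilde\Phi t$ and $t'$ are linked.
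\end{proof}

\section{Applications to annular links}\label{sec_applications}

We now prove Theorem \ref{thm_main_intro}, which we state again for convenience.

\begin{Theorem}\label{thm_main}
For every $n$ there is a constant $C_n$ such that every closed $n$-braid $L$ satisfies $\vol(L)\le C_n\log\dim\AKh(L)$.
\end{Theorem}

\begin{proof}
The volume is zero if $n\le2$. Suppose the theorem fails for some $n\ge3$. Then there is a sequence of $n$-braids $\beta$, with closures $L$ and $r=\dim\AKh(L)\ge2$, such that $\vol(L)/\log r\to\infty$. We omit the index of the sequence from the notation, and pass to subsequences freely. \emph{Bounded} means bounded along the sequence, and a quantity is called \emph{large} if its ratio to $\log r$ tends to infinity. Our goal is to find $Y$, $k$ and $(a,b)$ as in Theorem \ref{thm_orbit_intro} with $N(a,b;\beta^k)>r$.

\medskip
{\bf Step 1. The choice of the domain.}
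The Nielsen--Thurston decomposition of $\beta$ has fewer than $n$ components. Hence it has a component $S$ whose first return map $\psi$ is pseudo-Anosov, with $\vol(M_\psi)$ large. We use the notation of Lemma \ref{lem_volume}, and fix a threshold $\kappa$ which is sufficiently big in terms of the constants in Section \ref{subsec_proj}. For a domain $W\subsetneq S$, put
$$
w(W)=\sum_{Z\subseteq W}[\delta_Z]_\kappa,
$$
where the sum is over domains. If some subsequence has domains $W\subsetneq S$ with $w(W)$ large, choose one for which $W$ has the smallest possible number of ends. Otherwise let $W=S$. In either case, $w(Z)/\log r$ is uniformly bounded over all domains $Z\subsetneq W$.

Let $Y=\widehat W$. Let $k$ be the smallest positive integer such that $\beta^kY$ is not disjoint from $Y$, and put $\Phi=\beta^k$. The disks $Y,\dots,\beta^{k-1}Y$ are pairwise disjoint. The images of $\widehat S$ under powers of $\beta$ have disjoint boundaries and contain equally many punctures, so any two are disjoint or equal. It follows that $\Phi$ preserves $S$ and restricts to a power of $\psi$. If $W=S$, it restricts to $\psi$ itself.

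\medskip
{\bf Step 2. The choice of a point in $\cC(W)$.}
Let $(v_j)$ be a tight geodesic in $\cC(W)$ between the projections of $\Lambda^-$ and $\Lambda^+$. It is bi-infinite if $W=S$. By (S2), every domain $Z\subsetneq W$ with $\delta_Z\ge\kappa$ is disjoint from some vertex $v_{j(Z)}$. Put
$$
w_j=1+\sum_{j(Z)=j}\delta_Z.
$$
Each $Z$ in this sum lies in a component of $W-v_j$, so $w_j/\log r$ is uniformly bounded.

We claim that, with a suitable indexing and direction of the geodesic, there are vertices $v^\pm=v_{j_\pm}$ with the following properties.
\begin{itemize}
\item[(i)] $j_\pm\to\pm\infty$, and $\sum_{0\le j\le j_+}w_j$ is large.
\item[(ii)] If $c$ is a curve in $W$ at bounded distance from $v_0$, then $\Phi^{\pm1}c$ cuts $W$, and $d_W(\Phi^{\pm1}c,v^\pm)$ is bounded.
\end{itemize}

Suppose $W=S$. By hyperbolicity, $\psi$ shifts the geodesic by $\ell(\psi)$ up to a bounded error. Every $\psi$-orbit in Lemma \ref{lem_volume} with $\delta_Z\ge\kappa$ therefore has a member with $j(Z)$ at bounded distance from $[0,\ell(\psi)]$. The claim follows with $j_\pm=\pm\lfloor\ell(\psi)\rfloor$.

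Suppose $W\neq S$. Then $\sum_jw_j$ is large, and we index the geodesic so that the sums over $j<0$ and over $j>0$ are both large. Let $v^\pm$ be its endpoints. Then (i) holds, and $\delta_W\to\infty$. Either $\partial Y$ crosses $\Phi\partial Y$, or $\Phi Y=Y$. In both cases $W$ and $\Phi W$ are not disjoint. They are not nested either, since they are homeomorphic and $\Phi|_S$ is pseudo-Anosov. Apply (S3) to $\Lambda^+$ and to $\Lambda^-$. Since $\delta_W=\delta_{\Phi W}\to\infty$, the two bounded terms belong to different domains. After exchanging the names of $\Lambda^\pm$ if necessary, we conclude that $d_W(\Phi^{\pm1}\partial W,v^\pm)$ is bounded. A curve $c$ as in (ii) is far from $v^\pm$, so it crosses $\Phi^{\mp1}\partial W$. Hence $\Phi^{\pm1}c$ crosses $\partial W$ and cuts $W$. It is also disjoint from $\Phi^{\pm1}\partial W$, which proves (ii).

The claim has the following consequence.
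\begin{itemize}
\item[(iii)] Let $s$ be a curve in $W$ at bounded distance from $v_0$, and let $\gamma$ be a curve or an essential arc in $W$ at bounded distance from $v^+$. Then $i(s,\gamma)/r\to\infty$.
\end{itemize}
Indeed, we may replace an arc by a curve in its projection, since this multiplies intersection numbers by at most $2$. By (S2), we have $d_Z(s,\gamma)\ge\delta_Z/2$ whenever $j(Z)$ lies in $[0,j_+]$ and outside a bounded neighborhood of the two ends. Also $d_W(s,\gamma)-j_+$ is bounded. By (i) and (S4), with threshold $\kappa/2$, the number $\log i(s,\gamma)$ is large.

\medskip
{\bf Step 3. The choice of the cross.} There are two cases.

\smallskip
{\bf Case 1.} \emph{Along some subsequence, there is a curve $c$ in $W$ at bounded distance from $v_0$ with $d_c(v^-,v^+)\to\infty$.}

By (ii) and (S2), the distances $d_c(\Phi^{\pm1}c,v^\pm)$ are bounded. Therefore $d_c(\Phi^{-1}c,\Phi c)\to\infty$. A component $\gamma$ of $\Phi c\cap W$ is at bounded distance from $v^+$, so $d_W(c,\gamma)\to\infty$. Proposition \ref{prop_twist} and (iii) give a cross in $Y$ with $N(a,b;\Phi)/r\to\infty$.

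\smallskip
{\bf Case 2.} \emph{There is no such subsequence.}

Consider the sequences of domains $Z\subseteq W$ such that $d_Z(v^-,v^+)\to\infty$, and either $Z=W$ or $d_W(\partial Z,v_0)$ is bounded. The domain $W$ is an example. Choose one, along a subsequence, with the smallest possible number of ends. Let $(x_j)$ be a tight geodesic in $\cC(Z)$ between the projections of $v^-$ and $v^+$, indexed so that the indices of its endpoints tend to $\pm\infty$. If $Z=W$, take $x_j=v_j$.

We show that $i(x_j,x_{j'})$ is bounded for fixed $j<j'$. Let $Z'\subsetneq Z$ be a domain or an annulus which is cut by $x_j$ and $x_{j'}$. If all the vertices between them cut $Z'$, then $d_{Z'}(x_j,x_{j'})$ is bounded by (S2). Otherwise all the vertices before $x_j$ and after $x_{j'}$ cut $Z'$, so $d_{Z'}(x_j,x_{j'})$ differs from $d_{Z'}(v^-,v^+)$ by a bounded amount. In this situation $d_W(\partial Z',v_0)$ is bounded. Hence $d_{Z'}(v^-,v^+)$ is uniformly bounded, by the choice of $Z$ if $Z'$ is a domain, and by the assumption of this case if $Z'$ is an annulus. Now (S4), with a threshold above these bounds, shows that $i(x_j,x_{j'})$ is bounded.

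Conjugating $\beta$ does not change $L$. We may therefore assume that $Z$, $x_0$ and $x_3$ are constant along the sequence. Since $x_0$ and $x_3$ fill $Z$, each $x_j$ then takes finitely many values. Along a diagonal subsequence, the geodesics $(x_j)$ converge to a bi-infinite geodesic, and $\pi_Z(v^\pm)$ converge to its two endpoints $\cL^\pm$.

Fix a curve $m$ in $Z$. It is at bounded distance from $v_0$ in $\cC(W)$. By (ii), and by (S2) if $Z\neq W$, the curves $\Phi^{\pm1}m$ cut $Z$ and $d_Z(\Phi^{\pm1}m,v^\pm)$ is bounded. Thus $\pi_Z(\Phi^{\pm1}m)\to\cL^\pm$. By (iii), $i(m,\Phi m)/r\to\infty$. Proposition \ref{prop_limit} gives a cross in $\widehat Z\subseteq Y$ with $N(a,b;\Phi)/r\to\infty$.

\smallskip
In both cases we have contradicted Theorem \ref{thm_orbit_intro}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_volume_intro}]
Let $n$ be the top annular grading of $\AKh(L)$, and put $r=\dim\AKh(L)$. By \cite[Theorem 1.3]{XZ}, the condition $\dim\AKh(L,n)=1$ implies that $L$ is a closed $n$-braid. The annular grading is the weight grading for an action of $\mathfrak{sl}_2(\bC)$ \cite{GLW}, so $n<r$. We can therefore take $V(r)=\max_{n<r}C_n\log r$. The last assertion follows from the J{\o}rgensen--Thurston theorem \cite{Thu} on hyperbolic manifolds with bounded volume.
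\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_finite_intro}]
As above, $L$ has fewer than $r$ strands and its complement $M$ has bounded volume. Regard $M$ as the complement in $S^3$ of the union of $L$ and its axis, oriented so that $L$ winds positively about the axis. Let $x\in H^1(M;\bZ)$ be the linking number with this union, and let $y$ be the linking number with the axis. The class $x$ is dual to the given Seifert surface, and $y$ is dual to the fiber. Both classes have bounded Thurston norm. By straightening triangulations, we can represent their duals by singular surfaces with bounded area.

Suppose $x$ or $y$ is non-zero on a closed geodesic which has an embedded tube of radius $\rho$. In cylindrical coordinates $(\varrho,\theta,z)$ on the tube, the closed form $\sinh\varrho\,d\varrho\wedge d\theta$ has norm $1$. Its integral over the part of the dual surface in the tube is a non-zero multiple of $2\pi(\cosh\rho-1)$. Hence $\rho$ is bounded. Short geodesics have large tubes, so there is a uniform $\epsilon>0$ such that $x$ and $y$ vanish on every closed geodesic shorter than $\epsilon$.

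A primitive geodesic on which $y$ vanishes lifts to the infinite cyclic cover $\Sigma_n\times\bR$. If it is sufficiently short in terms of $n$, then it is homotopic to a simple closed curve in $\Sigma_n$ \cite{Ota}. The absolute value of $x$ on such a curve is the number of punctures it encloses, which is not zero. We conclude that the length of the shortest closed geodesic in $M$ has a uniform positive lower bound. By the J{\o}rgensen--Thurston theorem, there are only finitely many possibilities for $M$.

The Thurston norm of a hyperbolic manifold is non-degenerate. Thus for each $M$ there are finitely many possibilities for $x$, for $y$, and for the cusp of the axis. These data determine $L$. Indeed, the meridian of a component of $L$ spans the kernel of $y$ on its cusp, and the meridian of the axis is the class on its cusp with $x=y=1$.
\end{proof}

\end{document}
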